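\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\tD}{\widetilde{\mathcal{D}}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\spec}{\operatorname{spec}}

\begin{document}

\title[Small cap decoupling over convex bodies]{Small cap decoupling for nondegenerate curves over arbitrary convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a factor $N^\e$, the $(\ell^q,L^p)$ small cap decoupling constant of a nondegenerate curve in $\R^n$ over an arbitrary symmetric convex body, for all $n$, $2\le p<\infty$ and $q\ge1$. This gives sharp mean value estimates for Weyl sums over boxes with several short sides, and proves Demeter's square root cancellation conjecture for curves in $\R^4$.
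\end{abstract}

\maketitle

\section{Introduction}

Small cap decoupling concerns the $L^p$ mean of an exponential sum over a region that is too small for the usual decoupling theorem to separate its frequencies. For the moment curve, Demeter, Guth and Wang \cite{DGW} conjectured the sharp bound on the slabs $[0,1]^{n-1}\times[0,N^{-\sigma}]$ with $0\le\sigma\le n-1$. Guth and Maldague \cite{GM} proved it for $n=3$, and Maldague and Oh \cite{MO} treated the thinner slabs in $\R^3$, where an additional term appears. Jeong and Oh \cite{JO} recently settled the slab problem for all $n\ge4$. These theorems allow one short side and measure the coefficients in $\ell^p$ or $\ell^\infty$. Here we allow several short sides and every $\ell^q$ norm. In the continuous problem we allow every symmetric convex body and every nondegenerate curve. We begin with exponential sums.

\begin{theorem}\label{thm:sums}
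Let $Q=\prod_{j=1}^n[0,N^{-\sigma_j}]$, where $\sigma_1,\dots,\sigma_n\ge0$ and
\begin{equation}\label{eq:adm}
\sigma_{j+1}\ge\sigma_j+1\quad\text{whenever }\sigma_j>0 .
\end{equation}
For $2\le p<\infty$, $1\le q\le p$ and all $a_k\in\mathbb C$,
\[
\Big(\frac1{|Q|}\int_Q\Big|\sum_{k=1}^Na_ke\big(x\cdot(k,\dots,k^n)\big)\Big|^pdx\Big)^{\frac1p}
\le C_\e N^{E_{p,q}(\sigma)+\e}\Big(\sum_{k=1}^N|a_k|^q\Big)^{\frac1q},
\]
where $E_{p,q}(\sigma)=\max\big\{\frac12-\frac1q,\ \max_{0\le v\le u\le1}\Lambda(u,v)\big\}$ and
\begin{equation}\label{eq:Lambda}
\Lambda(u,v)=\Big(\frac12-\frac1q\Big)u+\frac v2-\frac1p\sum_{j=1}^n\big(v+(j-1)u-\sigma_j\big)_+ .
\end{equation}
\end{theorem}

For $q>p$, H\"older's inequality gives the exponent $E_{p,p}(\sigma)+\frac1p-\frac1q$. All these exponents are optimal; see \S\ref{sec:sharp}. Condition \eqref{eq:adm} says that $Q$, as a subset of the torus, is essentially preserved by the shears induced by $k\mapsto k+k_0$, $|k_0|\le N$.

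Consider a slab, so that $\sigma_1=\dots=\sigma_{n-1}=0$ and $0\le\sigma_n\le n$. If $n\ge3$ and $q\ge2$, then
\begin{equation}\label{eq:slab}
N^{E_{p,q}(\sigma)}\sim N^{\frac12-\frac1q}+N^{\frac{\sigma_n}n\left(1-\frac1q-\frac{n(n-1)}{2p}\right)}+N^{1-\frac1q-\frac{n(n+1)-2\sigma_n}{2p}} .
\end{equation}
Indeed, $\Lambda\le\frac12-\frac1q$ when $p\le n(n-1)$, and for larger $p$ the maximum lies on the line $u=v$. With $q=p$ we recover the slab estimates of \cite{GM,MO,JO}. The estimates with $q<p$ imply these and are in general stronger. For instance, when $n=3$ and $\sigma_3=2$, the $L^8$ mean is at most $C_\e N^{1/4+\e}\|a\|_4$, in place of $C_\e N^{3/8+\e}\|a\|_8$. For the parabola, $(\ell^q,L^p)$ small cap estimates are due to Fu, Guth and Maldague \cite{FGM}, and smaller caps are treated in \cite{MO,KWY}.

We turn to the continuous problem. Let $\gamma:[0,1]\to\R^n$ be smooth and \emph{nondegenerate}, meaning that $\det(\gamma',\dots,\gamma^{(n)})$ does not vanish. For an interval $I$ with left endpoint $t_I$, put
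\[
\Pi_I=\operatorname{conv}\{\pm\gamma'(t):t\in I\},\qquad \|x\|_I=\sup_{t\in I}|x\cdot\gamma'(t)| .
\]
The set $\gamma(t_I)+|I|\Pi_I$ is comparable to the usual $|I|\times\dots\times|I|^n$ box around $\gamma(I)$. Let $\Omega\subset\R^n$ be a convex body symmetric about the origin, with polar body $\Omega^*$. Let $N$ be a power of two and fix $A\ge1$. To each dyadic interval $\theta\subset[0,1]$ of length $1/N$ we attach the small cap
\[
\mC_\theta=\gamma(t_\theta)+A\big(N^{-1}\Pi_\theta+\Omega^*\big).
\]
These are the Fourier supports produced by localizing to $\Omega$. The caps of \cite{GM,MO,JO} correspond to $N=R^\beta$ and $\Omega=[-N^n,N^n]^{n-1}\times[-R,R]$. Let $\Dec_{p,q}(\Omega,N)$ be the best constant in
\[
\Big\|\sum_\theta f_\theta\Big\|_p\le\Dec_{p,q}(\Omega,N)\Big(\sum_\theta\|f_\theta\|_p^q\Big)^{\frac1q}
\]
for Schwartz functions $f_\theta$ with Fourier support in $\mC_\theta$. We express it through the sets
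\[
U_{I,r}=\{x\in\Omega:\|x\|_I\le r\},
\]
which are versions of the wave envelopes of \cite{GWZ}, truncated to $\Omega$.

\begin{theorem}\label{thm:main}
Let $2\le p<\infty$ and $1\le q\le p$. Define
\begin{equation}\label{eq:D}
D_{p,q}(\Omega,N)=N^{\frac12-\frac1q}+\max_{I,r}\ (N|I|)^{\frac12-\frac1q}\Big(\frac Nr\Big)^{\frac12}
\bigg(\frac{|U_{I,r}|}{\max_{\theta\subset I}|U_{\theta,N}|}\bigg)^{\frac1p},
\end{equation}
where $I\subset[0,1]$ and $r$ are dyadic and $|I|^{-1}\le r\le N$. Then
\[
c\,D_{p,q}(\Omega,N)\le\Dec_{p,q}(\Omega,N)\le C_\e N^\e D_{p,q}(\Omega,N),
\]
with constants $c,C_\e>0$ independent of $\Omega$ and $N$.
\end{theorem}

The constant for $q>p$ is given in Remark \ref{rem:bigq}. In a large range of exponents, the volume of the caps already controls the constant:
\begin{equation}\label{eq:two}
D_{p,q}(\Omega,N)\lesssim N^{\frac12-\frac1q}+N^{1-\frac1q}\max_\theta|\mC_\theta|^{\frac1p}
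\qquad\text{if}\quad\frac1q+\frac{n(n+1)}{2p}\le1 .
\end{equation}
As an illustration, let $\gamma$ be the moment curve, $n\ge2$, and $\Omega=[-N^2,N^2]^n$. Then $\Dec_{p,p}(\Omega,N)\lesssim_\e N^{1/2-1/p+\e}$ holds exactly for $p\le\min(4n-2,22)$. This problem is discussed by Jung \cite{Ju}, who proved the case $n=3$. We check both statements in \S\ref{sec:sums}.

Our last result is a consequence of \eqref{eq:two}.

\begin{corollary}\label{cor:sqrt}
Let $1\le k<n$, and let $(t,\dots,t^k,\phi_{k+1}(t),\dots,\phi_n(t))$ be smooth and nondegenerate on a compact interval $T$. For $k<j\le n$, let $\omega_j$ be any interval of length $N^{\ell_j}$, where $0\le\ell_j\le k+1$. Suppose that
\[
p:=k(k+1)+2\sum_{j>k}\ell_j\ \ge\ \frac{n(n+1)}2+1 .
\]
Then, with $Q=[0,1]^k\times\prod_{j>k}\omega_j$ and $|a_h|\le1$,
\[
\frac1{|Q|}\int_Q\Big|\sum_{h\in\mathbb Z\cap NT}a_he\Big(\sum_{j\le k}h^jx_j+\sum_{j>k}\phi_j\Big(\frac hN\Big)x_j\Big)\Big|^pdx\le C_\e N^{\frac p2+\e}.
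\]
\end{corollary}

For $k=2$, $n=4$ and $11\le p\le12$, this is the bound conjectured by Demeter \cite[Conjectures 1.1 and 8.1]{De}, who also showed that it can fail for $p<11$. Bourgain \cite{Bo} proved the case $(\ell_3,\ell_4)=(2,1)$, and Demeter the case $p=12$, $\frac32\le\ell_3<2$. For the moment curve, Glidewell \cite{Gl} treated $2\le\ell_3\le3$ with $\ell_4\le1$. Fang, Fang, Guo and He \cite{FFGH} covered the whole conjectured range for the moment curve when $a_h=1$ and $\omega_j=[0,N^{\ell_j}]$.

We do not remove the factor $N^\e$. Also, for integer frequencies and boxes violating \eqref{eq:adm}, the upper bound supplied by Theorem \ref{thm:main} need not be sharp. That problem is arithmetic: $\sigma=(1,2,0)$ leads to the moments of $\sum_ka_ke(k^3x)$, about which we prove nothing new.

The proof uses the high-low method of \cite{GSW,GMW}. As in \cite{GM,GGW,JO}, the high frequencies lie near a cone over a curve of lower dimension. Unlike \cite{GM,JO}, we do not prune wave packets and we use no sharp square function estimate. Instead we run the high-low argument on sums $\sum_J|f_J|^a$, with the exponent $a\le2$ dictated by the Hausdorff--Young inequality. The only deep input is the theorem of Bourgain, Demeter and Guth \cite{BDG} in dimensions at most $n-1$.

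\subsection{Sharpness of theorems}\label{sec:sharp}

Every example uses independent random signs $\varepsilon_i$ and the inequality
\begin{equation}\label{eq:signs}
\mathbb E\Big|\sum_i\varepsilon_iz_i\Big|^p\ge\Big(\sum_i|z_i|^2\Big)^{p/2}.
\end{equation}

Consider Theorem \ref{thm:sums} first. Taking $a_k=\varepsilon_k$ gives the exponent $\frac12-\frac1q$. Next, modulating the $a_k$, we may center $Q\subset\mathbb T^n$ at the origin. Take powers of two $h\sim N^v$ and $H\sim N^u$ with $h\le H\le N$, and an integer $0\le k_0\le N-H$. Write $\sum_jx_j(k_0+k)^j=y_0+\sum_{j\ge1}y_jk^j$. Then $x\mapsto(y_1,\dots,y_n)$ is an automorphism of $\mathbb T^n$, with $x_j=\sum_{i\ge j}\binom ij(-k_0)^{i-j}y_i$. By \eqref{eq:adm}, for small $c$ the set
\[
\big\{x:\ |y_j|\le c\min(N^{-\sigma_j},h^{-1}H^{1-j})\text{ for }1\le j\le n\big\}
\]
lies in $Q$. Its relative measure is $\sim N^{-\sum_j(v+(j-1)u-\sigma_j)_+}$. Divide $(k_0,k_0+H]$ into blocks of $h$ integers. On this set the phase varies by at most $1/10$ along each block. Let $a_k$ be a random sign, constant on each block, and zero outside $(k_0,k_0+H]$. By \eqref{eq:signs}, the $p$-th power of the sum has expectation $\gtrsim(Hh)^{p/2}$ on the set. Since $\|a\|_q=H^{1/q}$, we obtain the exponent $\Lambda(u,v)$. Using $\sim N/H$ disjoint intervals at once multiplies the lower bound for the $p$-th moment by $N/H$, while $\|a\|_q\le N^{1/q}$. This proves sharpness for $q>p$.

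We now prove the lower bound in Theorem \ref{thm:main}. The functions $f_\theta=\varepsilon_\theta e(x\cdot\gamma(t_\theta))\psi$, with $\widehat\psi$ supported in $\Omega^*$, give the first term of \eqref{eq:D}. Fix $I$ and $r$. The polar body of $U_{\theta,N}$ lies in $N^{-1}\Pi_\theta+\Omega^*$. By John's theorem there is a Schwartz function $\psi_\theta\ge0$ with Fourier support in this polar body, such that $\psi_\theta\ge1$ on $U_{\theta,N}$ and $\|\psi_\theta\|_p^p\lesssim|U_{\theta,N}|$. For dyadic $J\subset I$ of length $1/r$ and $\theta\subset J$, put $f_\theta=\varepsilon_Je(x\cdot\gamma(t_\theta))\psi_\theta$, and let the other $f_\theta$ vanish. If $x\in\frac1{10}U_{I,r}$, then $x\in U_{\theta,N}$ and $|x\cdot(\gamma(t_\theta)-\gamma(t_J))|\le\frac1{10}$. Hence $|\sum_{\theta\subset J}f_\theta(x)|\gtrsim N/r$, and
\[
\mathbb E\Big\|\sum_\theta f_\theta\Big\|_p^p\gtrsim(r|I|)^{p/2}(N/r)^p\,|U_{I,r}| .
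\]
This gives the second term of \eqref{eq:D}.

\subsection{Notations}

We write $e(t)=e^{2\pi it}$, $t_+=\max(t,0)$, $\spec f=\operatorname{supp}\widehat f$, and
\[
d_m=\frac{m(m-1)}2 .
\]
Note that $d_m+1\ge m$ and $d_{m+1}+1\ge2m$. The notation $X\lessapprox Y$ means $X\le C_\e N^\e Y$ for every $\e>0$. Two symmetric convex bodies are \emph{comparable} if each lies in a bounded dilate of the other. A \emph{bump adapted to} such a body is a multiple of $\psi\circ L$, where $\psi$ belongs to a bounded set of Schwartz functions and the linear map $L$ makes the body comparable to the unit ball.

Let $\mP_\delta(I)$ be the partition of a dyadic interval $I$ into dyadic intervals of length $\delta$, and let $\mP_\delta=\mP_\delta([0,1])$. Given functions indexed by short dyadic intervals, $f_I$ is the sum of those whose interval lies in $I$, and
\[
S_rf_I=\Big(\sum_{J\in\mP_{1/r}(I)}|f_J|^2\Big)^{1/2}.
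\]
The sets $\Pi_I$ increase with $I$, and $\gamma(t)-\gamma(t')\in|t-t'|\Pi_I$ for $t,t'\in I$. In particular, if $\spec f_\theta\subset\mC_\theta$ for all $\theta$, then
\begin{equation}\label{eq:nest}
\spec f_I\subset\gamma(t_I)+A\big(|I|\Pi_I+\Omega^*\big).
\end{equation}
The polar body of $\Pi_I$ is $\{\|x\|_I\le1\}$. For a nondegenerate curve in $\R^n$,
\begin{equation}\label{eq:norm}
|I|^{n-1}|x|\lesssim\max_{1\le j\le n}|I|^{j-1}|x\cdot\gamma^{(j)}(t_I)|\sim\|x\|_I\lesssim|x| .
\end{equation}
For short $I$ this follows from Taylor's formula, whose error is $O(|I|^n|x|)$. For the other $I$ it follows by monotonicity.

\section{Reduction to a decoupling inequality for boxes}

Let $\mathfrak C(A)$ be the class of smooth curves $\gamma=(\phi_1,\dots,\phi_n)$ on $[0,1]$ such that
\[
|\gamma^{(j)}|\le A\quad(1\le j\le n+1),\qquad
\big|\det(\phi_i^{(j)})_{1\le i,j\le m}\big|\ge A^{-1}\quad(1\le m\le n).
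\]

\begin{theorem}\label{thm:box}
Let $\gamma\in\mathfrak C(A)$, $N\ge2$ and $\Omega=\prod_j[-L_j,L_j]$, where $L_1\ge\dots\ge L_n>0$. Define $\sigma_j$ by $N^{j-\sigma_j}=\min(L_j,N^j)$. For $2\le p<\infty$ and $1\le q\le p$,
\[
\Dec_{p,q}(\Omega,N)\le C_\e N^{E_{p,q}(\sigma)+\e},
\]
where $C_\e$ depends only on $\e,n,A,p,q$.
\end{theorem}

These $\sigma_j$ satisfy \eqref{eq:adm}. To deduce Theorem \ref{thm:main} we need two lemmas.

\begin{lemma}\label{lem:vol}
In the setting of Theorem \ref{thm:box}, we have $|U_{I,r}|\sim\prod_j\min(L_j,r|I|^{1-j})$ and $D_{p,q}(\Omega,N)\sim N^{E_{p,q}(\sigma)}$.
\end{lemma}

\begin{proof}
The matrix with columns $\gamma'(t_I),\dots,\gamma^{(n)}(t_I)$ has leading principal minors of size $\sim1$. So it factors as $\mathbf L\mathbf U$, where $\mathbf L$ is lower triangular, $\mathbf U$ is upper triangular, and both are bounded with bounded inverses. Let $G=\prod_j[-|I|^{j-1},|I|^{j-1}]$. By \eqref{eq:norm}, $\Pi_I$ is comparable to $\mathbf L\mathbf UG$. Since the sides of $G$ decrease, $\mathbf UG$ is comparable to $G$. Since the numbers $1/L_j$ increase, $\mathbf L\Omega^*$ is comparable to $\Omega^*$. Thus the polar body of $U_{I,r}$ is comparable to $\mathbf L(r^{-1}G+\Omega^*)$, which gives the volume.

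If $N|I|=N^u$ and $N/r=N^v$, the corresponding term of \eqref{eq:D} is therefore $\sim N^{\Lambda(u,v)}$. As $\Lambda$ is Lipschitz, restricting to dyadic parameters changes the maximum of $N^\Lambda$ by a bounded factor.
\end{proof}

The next decomposition is in the spirit of those used for restriction to polynomial curves \cite{DW}.

\begin{lemma}\label{lem:whitney}
Let $\gamma$ be a polynomial curve in $\R^n$ of degree at most $k$ which lies in no affine hyperplane. Every dyadic interval $I_0\subset[0,1]$ with $|I_0|\ge1/N$ can be partitioned into $O_k(\log2N)$ dyadic intervals $I$ of length at least $1/N$ with the following property. If $|I|>1/N$, then
\[
\gamma(t_I+|I|t)=\gamma(t_I)+\sum_{j=1}^nL_j\phi_j(t)\mathbf e_j
\]
for an orthonormal basis $(\mathbf e_j)$, numbers $L_1\ge\dots\ge L_n>0$, and a curve $(\phi_1,\dots,\phi_n)\in\mathfrak C(A_k)$. Here $A_k$ depends only on $k$.
\end{lemma}

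\begin{proof}
For $1\le m\le n$, the function $|\gamma'\wedge\dots\wedge\gamma^{(m)}|^2$ is a nonzero polynomial of bounded degree. Let $Z$ be the set of complex zeros of these polynomials, and let $c=c(k)>0$ be small. Take the maximal dyadic $I\subset I_0$ for which $|I|=1/N$ or $\operatorname{dist}(t_I,Z)\ge2|I|/c$. Any such $I\ne I_0$ is within $O(|I|/c)$ of $Z$, so there are $O_k(1)$ of each length.

Let $|I|>1/N$. Put $\Gamma(t)=\gamma(t_I+|I|t/c)-\gamma(t_I)$ and $\Delta_m=|\Gamma'\wedge\dots\wedge\Gamma^{(m)}|$. The implicit constants below do not depend on $c$. The zeros of $\Delta_m^2$ have modulus at least $2$, so $\Delta_m(0)\sim\sup_{[0,1]}\Delta_m$.

Let $L_1\ge\dots\ge L_n>0$ be the singular values of the coefficient matrix of $\Gamma$. In some orthonormal basis the components of $\Gamma$ are $L_jP_j$, where the polynomials $P_j$ vanish at $0$ and have orthonormal coefficient vectors. Hence $\Delta_m^2=\sum_{\#S=m}W_S^2\prod_{j\in S}L_j^2$, where $W_S$ is the Wronskian of $(P_j')_{j\in S}$. By compactness, $\sup_{[0,1]}|W_S|\sim1$. It follows that
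\begin{equation}\label{eq:sing}
\Delta_m(0)\sim L_1\cdots L_m .
\end{equation}
Now obtain $(\mathbf e_j)$ by applying the Gram--Schmidt process to $\Gamma'(0),\dots,\Gamma^{(n)}(0)$. Then $\Gamma\cdot\mathbf e_j=\sum_{l\ge j}c_{jl}t^l$, and \eqref{eq:sing} gives $|c_{jj}|\sim L_j$. The product $c_{11}\cdots c_{j-1,j-1}c_{jl}$ is a $j\times j$ minor of the coefficient matrix, so its modulus is at most $L_1\cdots L_j$. Hence $|c_{jl}|\lesssim L_j$.

The polynomials $\Phi_j=L_j^{-1}\Gamma\cdot\mathbf e_j$ thus have bounded coefficients, and the matrix $(\Phi_i^{(j)}(0))$ is triangular with diagonal entries of size $\sim1$. If $c$ is small, the leading principal minors of $(\Phi_i^{(j)})$ have size $\sim1$ on $[0,c]$. Take $\phi_j(t)=\Phi_j(ct)$.
\end{proof}

\begin{proof}[Proof that Theorem \ref{thm:box} implies Theorem \ref{thm:main}]
The lower bound was proved in \S\ref{sec:sharp}. For the upper bound we may take $N$ large. By the triangle inequality it suffices to estimate $f_{I_0}$ for a dyadic interval $I_0$ of length $\sim N^{-\e}$.

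On $I_0$, a Taylor polynomial of degree $k=O(n/\e)$, $k\ge n$, approximates $\gamma$ in $C^1$ to within $N^{-2n}$. It lies in no affine hyperplane. By \eqref{eq:norm}, replacing $\gamma$ by this polynomial changes the norms $\|\cdot\|_I$, for $I\subset I_0$ with $|I|\ge1/N$, by a factor of at most $2$. The old caps lie in the new ones once $A$ is multiplied by a constant. So we may assume that $\gamma$ is this polynomial.

The caps and the volume ratios in \eqref{eq:D} are compatible with linear changes of variables. By John's theorem we may therefore assume that $\Omega$ is comparable to the unit ball. Apply Lemma \ref{lem:whitney}. At the cost of a factor $O_k(\log N)$, it suffices to estimate $f_I$ for one of its intervals, and the case $|I|=1/N$ is trivial. Otherwise, reparametrize $I$ by $[0,1]$ and apply the map $\xi\mapsto\big(L_j^{-1}(\xi-\gamma(t_I))\cdot\mathbf e_j\big)_j$ in frequency. The curve now belongs to $\mathfrak C(A_k)$, the body is comparable to $\prod_j[-L_j,L_j]$, and $N$ and $r$ have become $N|I|$ and $r|I|$. By Theorem \ref{thm:box} and Lemma \ref{lem:vol}, the decoupling constant is $\lessapprox$ the expression \eqref{eq:D} for these data. Each of its terms is bounded by a constant times a term of the original $D_{p,q}(\Omega,N)$.
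\end{proof}

\begin{remark}\label{rem:bigq}
For $p<q\le\infty$, Theorem \ref{thm:main} holds with the maximum in \eqref{eq:D} replaced by
\[
\max_{I,\delta,r}\ \frac{(N\delta)^{1/2}(N/r)^{1/2}}{(N|I|)^{1/q}}
\bigg(\frac{\sum_{I'\in\mP_\delta(I)}|U_{I',r}|}{\max_{\theta\subset I}|U_{\theta,N}|}\bigg)^{\frac1p},
\qquad \frac1N\le\frac1r\le\delta\le|I| .
\]
For the lower bound, use the functions of \S\ref{sec:sharp} and the inequality $(S_rf_I)^p\ge\sum_{I'}(S_rf_{I'})^p$. For the upper bound, apply the case $q=p$ and H\"older's inequality on each interval $I$ of Lemma \ref{lem:whitney}. On such an interval, by Lemma \ref{lem:vol}, the volumes are essentially independent of the positions of $I'$ and $\theta$.
\end{remark}

\section{Preliminary}\label{sec:prelim}

In this section we work in $\R^m$ and write $d=d_m$. The curve $\gamma:[0,1]\to\R^m$ is \emph{normalized}: the vectors $\gamma'(0),\dots,\gamma^{(m)}(0)$ form the standard basis, and $|\gamma^{(m+1)}|\le c_m$ for a small constant $c_m$. Then \eqref{eq:norm} holds uniformly, with $m$ in place of $n$, and $|\gamma(t)-\gamma(t')|\sim|t-t'|$. Taking divided differences of the columns gives
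\begin{equation}\label{eq:vdm}
\det\big(\gamma'(t_1),\dots,\gamma'(t_m)\big)\sim\prod_{i<j}(t_j-t_i),\qquad t_1<\dots<t_m .
\end{equation}
The parameters $K,M,r,r_1,\rho$ are powers of two. Exponents denoted by $C$ do not depend on $\e$.

\subsection{A high lemma}

We use the theorem of \cite{BDG} in its formulation with parallelepipeds, for which see \cite{GLYZ}.

\begin{theorem}[Bourgain--Demeter--Guth]\label{thm:BDG}
Let $m\ge2$ and $\mu(t)=(t,\dots,t^{m-1})$. For $0\le i<K$, let $G_i$ be a Schwartz function on $\R^{m-1}$ with
\[
\spec G_i\subset\Big\{\mu(i/K)+\sum_{j=1}^{m-1}\lambda_j\mu^{(j)}(i/K):|\lambda_j|\le C_0K^{-j}\Big\}.
\]
Then $\|\sum_iG_i\|_{2d}\lesssim_{\e,C_0}K^\e(\sum_i\|G_i\|_{2d}^2)^{1/2}$.
\end{theorem}

Insert smooth Fourier projections to these parallelepipeds, and interpolate the resulting linear operator with the trivial bound from $\ell^1(L^\infty)$ to $L^\infty$. This gives
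\begin{equation}\label{eq:BDG}
\Big\|\sum_iG_i\Big\|_P\lesssim_\e K^\e\Big(\sum_i\|G_i\|_P^c\Big)^{\frac1c}
\qquad\text{if}\quad 2d\le P<\infty,\quad1-\frac dP\le\frac1c\le1 .
\end{equation}
By Fubini's theorem and Minkowski's inequality, \eqref{eq:BDG} also holds on $\R^m$ if the support condition is imposed only on the last $m-1$ frequency variables.

The following lemma is a weighted decoupling inequality for the cone generated by $\gamma'$. It is a relative of refined decoupling \cite{GIOW,CLPY}, with $\sum_JV_J$ in the role of the multiplicity. The passage from the curve to the cone follows Pramanik and Seeger \cite{PS}.

\begin{lemma}[High lemma]\label{lem:high}
Let $m\ge2$, $1\le b\le s<\infty$, $s(1-1/b)\le d$ and $P=\max(s,2d)$. Let $K$ be large, $K_1=K^{m+1}$, $M\le K^{1/\e}$ and $|\xi_0|\ge1/(2K)$. For $J$ in a subset of $\mP_{1/M}$, let $F_J$ be a bounded function with $\spec F_J\subset\Pi_J\cap B(\xi_0,1/K_1)$. Let $V_J\in L^s$ be positive, with $|F_J|\le V_J$ and
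\begin{equation}\label{eq:mod}
V_J(x+y)\le(1+\|y\|_J/K_1)^{m+1}V_J(x)\qquad\text{for all }x,y .
\end{equation}
Then
\[
\Big\|\sum_JF_J\Big\|_s\lesssim_\e K^C\Big(\sum_J\|V_J\|_s^b\Big)^{\frac s{bP}}\Big\|\sum_JV_J\Big\|_s^{1-\frac sP}.
\]
\end{lemma}

\begin{proof}
We consider only dyadic intervals $\tau$ which contain one of the given $J$. Put
\[
X_\tau=\Big(\int|F_\tau|^PV_\tau^{s-P}\Big)^{1/s}.
\]
Then $X_J\le\|V_J\|_s$, and H\"older's inequality gives $\|F_\tau\|_s\le X_\tau^{s/P}\|V_\tau\|_s^{1-s/P}$. So it suffices to prove
\begin{equation}\label{eq:Xgoal}
X_{[0,1]}\lesssim_\e K^C\Big(\sum_JX_J^b\Big)^{1/b}.
\end{equation}
Suppose that $\tau$ is divided into $L$ intervals $\tau'$. Since $V_\tau\ge V_{\tau'}$ and $b\le s\le P\le2ds$, we have the crude bound
\begin{equation}\label{eq:crude}
X_\tau\le L^{2d}\Big(\sum_{\tau'}X_{\tau'}^b\Big)^{1/b}.
\end{equation}
We claim that
\begin{equation}\label{eq:step}
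X_\tau\lesssim_\e K^\e\Big(\sum_{\tau'\in\mP_{|\tau|/K}(\tau)}X_{\tau'}^b\Big)^{1/b}
\qquad\text{if}\quad\frac{K_1}M\le|\tau|\le\frac1{K_1}.
\end{equation}
This implies \eqref{eq:Xgoal}. Indeed, if $M\le K_1^2$, then \eqref{eq:crude} suffices. Otherwise, use \eqref{eq:crude} to reach length $1/K_1$, then \eqref{eq:step} at most $1/\e$ times to get below length $K_1/M$, and then \eqref{eq:crude} again.

We prove \eqref{eq:step}, assuming as we may that $F_\tau\ne0$. Let $T$ be the linear map sending $|\tau|^{j-1}\gamma^{(j)}(t_\tau)/(j-1)!$ to the $j$-th standard basis vector. By Taylor's formula,
\[
T\gamma'(t_\tau+|\tau|y)=(1,\mu(y))+O(|\tau|),\qquad0\le y\le1 .
\]
In particular, $T\Pi_\tau$ is bounded. Let $J\subset\tau$ and $\xi\in\spec F_J$. Then $\xi=\int_J\gamma'\,d\nu$ for a signed measure $\nu$ of total variation at most $1$. Put $\lambda=\nu(J)$ and $y_J=(t_J-t_\tau)/|\tau|$. Since $|\tau|$ and $|J|/|\tau|$ are at most $1/K_1$,
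\[
\xi=\lambda\gamma'(t_\tau)+O(K_1^{-1}),\qquad T\xi=\lambda(1,\mu(y_J))+O(K_1^{-1}).
\]
The first identity and $|\xi-\xi_0|\le1/K_1$ show that $|\lambda|\gtrsim1/K$ and $\lambda=\lambda_\tau+O(K_1^{-1})$, where $\lambda_\tau=\xi_0\cdot\gamma'(t_\tau)/|\gamma'(t_\tau)|^2$. Consequently,
\begin{equation}\label{eq:cyl}
\lambda_\tau^{-1}T\big(\spec F_J+K_1^{-1}\Pi_\tau\big)\subset B\big((1,\mu(y_J)),CK^{-m}\big).
\end{equation}

Let $\psi$ be a bump adapted to $\{\|y\|_\tau\le K_1\}$, with $\spec\psi\subset K_1^{-1}\Pi_\tau$ and $\|\psi\|_P=1$. For $I$ equal to $\tau$ or to one of the $\tau'$, set
\[
\beta_I(z)=\|F_I\,\psi(\cdot-z)\|_P,\qquad Z_I=\big(\beta_I^PV_I^{s-P}\big)^{1/s}.
\]
Since $\|y\|_J\le\|y\|_\tau$, the function $V_I$ satisfies \eqref{eq:mod} with $\|y\|_\tau$ in place of $\|y\|_J$. Hence $\int|\psi(x-z)|^PV_I(z)^{s-P}dz\sim V_I(x)^{s-P}$, and so $\|Z_I\|_s\sim X_I$.

Define $c$ by $\frac1c=\frac s{bP}+1-\frac sP$. Our hypothesis gives $1-\frac dP\le\frac1c\le1$. By \eqref{eq:cyl}, we may apply \eqref{eq:BDG} to the functions $F_{\tau'}\psi(\cdot-z)$ after a linear change of variables. Together with H\"older's inequality this gives, at every $z$,
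\[
\beta_\tau\lesssim_\e K^\e\Big(\sum_{\tau'}\big(Z_{\tau'}^{s/P}V_{\tau'}^{1-s/P}\big)^c\Big)^{\frac1c}
\le K^\e\Big(\sum_{\tau'}Z_{\tau'}^b\Big)^{\frac s{bP}}V_\tau^{1-\frac sP}.
\]
Thus $Z_\tau\lesssim_\e K^{\e P/s}(\sum_{\tau'}Z_{\tau'}^b)^{1/b}$ for every $\e>0$. Taking $L^s$ norms and using Minkowski's inequality proves \eqref{eq:step}.
\end{proof}

\subsection{A high-low inequality}

For the rest of the section, let $M\le r\le r_1\le N$. Let $f_\omega$, $\omega\in\mP_{1/r_1}$, be Schwartz functions such that
\begin{equation}\label{eq:hyp}
\spec f_\omega\subset\gamma(t_\omega)+Ar_1^{-1}\Pi_J\qquad\text{whenever }\omega\subset J\in\mP_{1/M}.
\end{equation}
Sums over $J$ run over $\mP_{1/M}$.

\begin{proposition}\label{prop:hl}
For $1\le a\le2\le p<\infty$ and $1\le q\le p$,
\[
\Big\|\Big(\sum_J(S_rf_J)^a\Big)^{\frac1a}\Big\|_p\lessapprox
M^{\left(\frac1a-\frac1q-\frac dp\right)_+}\Big(\sum_J\|S_rf_J\|_p^q\Big)^{\frac1q}+\sum_J\|S_{r_1}f_J\|_p .
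\]
\end{proposition}

The proof uses two families of weights. Fix $w$ with $\int w=1$, $w(y)\sim(1+|y|)^{-2m-2}$ and $\spec w\subset B(0,1)$. One obtains it by convolving $(1+|y|)^{-2m-2}$ with a nonnegative Schwartz function of small spectrum. Put $w_\rho=\rho^{-m}w(\cdot/\rho)$. Let $W_{J,\rho}$ be the multiple of $(1+\|y\|_J/\rho)^{-m-1}$ with integral one. Then
\begin{gather}
W_{J,\rho}(x+y)\le(1+\|y\|_J/\rho)^{m+1}W_{J,\rho}(x),\label{eq:W1}\\
w_\rho*W_{J,\rho}\sim W_{J,\rho},\qquad W_{J,\rho}*W_{J,\rho'}\sim W_{J,\rho'}\quad(\rho\le\rho').\label{eq:W2}
\end{gather}
The first part of \eqref{eq:W2} follows from \eqref{eq:W1} and $\|y\|_J\lesssim|y|$. The second follows, after a linear change of variables, from the semigroup property of the Poisson kernel. Define
\[
g_J=(S_rf_J)^2,\qquad h_{J,\rho}=(g_J*W_{J,\rho})^{a/2}.
\]

\begin{lemma}\label{lem:low}
Let $s=p/a$ and $r\le\rho\le\rho'\le r_1$. Then
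\begin{enumerate}
\item[(i)] $(S_rf_J)^a\lesssim h_{J,r}$ and $h_{J,\rho}*w_{\rho'}\lesssim h_{J,\rho'}$;
\item[(ii)] $\|h_{J,\rho}\|_s\le\|S_rf_J\|_p^a$ and $\|h_{J,r_1}\|_s\lesssim\|S_{r_1}f_J\|_p^a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $g_J$ is a sum of products $f_\omega\overline{f_{\omega'}}$, where $\omega,\omega'\in\mP_{1/r_1}(J)$ and $|t_\omega-t_{\omega'}|\le1/r$. Such a product has spectrum in
\[
\gamma(t_\omega)-\gamma(t_{\omega'})+2Ar_1^{-1}\Pi_J\ \subset\ \big(|t_\omega-t_{\omega'}|+2Ar_1^{-1}\big)\Pi_J .
\]
The set on the left meets $B(0,1/\rho')$ only if $|t_\omega-t_{\omega'}|\lesssim1/\rho'$. Hence $\spec g_J\subset Cr^{-1}\Pi_J$ and $\spec(g_J*w_{\rho'})\subset C(\rho')^{-1}\Pi_J$. Convolving with reproducing bumps, we get
\[
g_J\lesssim g_J*W_{J,r},\qquad g_J*w_{\rho'}\lesssim g_J*w_{\rho'}*W_{J,\rho'}\lesssim g_J*W_{J,\rho'} .
\]
Since $a\le2$, Jensen's inequality and \eqref{eq:W2} now give
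\[
h_{J,\rho}*w_{\rho'}\le(g_J*w_{\rho'}*W_{J,\rho})^{a/2}\lesssim h_{J,\rho'} .
\]
This proves (i).

The first part of (ii) is Young's inequality in $L^{p/2}$. Only pairs with $|t_\omega-t_{\omega'}|\lesssim1/r_1$ contribute to $g_J*w_{r_1}$, so $g_J*w_{r_1}\lesssim(S_{r_1}f_J)^2*w_{r_1}$. Convolving with $W_{J,r_1}$ and using \eqref{eq:W2} and Young's inequality gives the second part.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hl}]
If $m=1$ or $q\le a$, the inequalities of Minkowski and H\"older suffice. So let $m\ge2$ and $q>a$. If $\frac1a-\frac1q-\frac dp>0$, H\"older's inequality reduces matters to the smaller $q$ for which this number vanishes. Thus we may assume that $s=p/a$ and $b=q/a$ satisfy $1\le b\le s$ and $s(1-1/b)\le d$. We may also assume that $N$ is large in terms of $\e$, and we discard those $J$ with $g_J=0$.

Let $K$ be the least power of two with $K\ge N^\e$, and let $K_1=K^{m+1}$. Put $Y(\rho)=\|\sum_Jh_{J,\rho}\|_s$, and choose a dyadic $\rho\in[r,r_1]$ maximizing $\rho^\e Y(\rho)$. By Lemma \ref{lem:low}(i), the $a$-th power of the quantity to be estimated is
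\begin{equation}\label{eq:Yr}
\lesssim Y(r)\le N^\e Y(\rho).
\end{equation}
If $K_1\rho>r_1$, then $W_{J,\rho}\le K_1^mW_{J,r_1}$. Lemma \ref{lem:low}(ii) gives $Y(\rho)\lesssim K^C(\sum_J\|S_{r_1}f_J\|_p)^a$, and we are done. Otherwise, maximality gives
\begin{equation}\label{eq:max}
Y(K\rho)\le K^{-\e}Y(\rho),\qquad Y(K_1\rho)\le Y(\rho).
\end{equation}

Let $H_J$ be the convolution of $h_{J,\rho}$ with a nonnegative bump of integral one, adapted to $\{\|y\|_J\le\rho\}$ and with spectrum in $\rho^{-1}\Pi_J$. By \eqref{eq:W1}, $H_J\sim h_{J,\rho}$. All $H_J$ have spectrum in $B(0,C/\rho)$. On a neighborhood of this ball, take a smooth partition of unity $\widehat{\chi_0}+\sum_{i\ge1}\widehat{\chi_i}$ as follows. The function $\widehat{\chi_0}$ is a cutoff to $B(0,2/(K\rho))$ which equals $1$ on $B(0,1/(K\rho))$. The remaining $O(K_1^m)$ functions are cutoffs to balls of radius $1/(K_1\rho)$ whose centers have modulus at least $1/(2K\rho)$. Then $|\chi_0|\lesssim w_{K\rho}$, and $|\chi_i|\lesssim w_{K_1\rho}$ for $i\ge1$. By Lemma \ref{lem:low}(i),
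\[
|H_J*\chi_0|\lesssim h_{J,K\rho},\qquad|H_J*\chi_i|\lesssim h_{J,K_1\rho}\quad(i\ge1).
\]
For each $i\ge1$, dilate by $\rho$ and apply Lemma \ref{lem:high} to $F_J=H_J*\chi_i$, with $V_J$ a constant multiple of $h_{J,K_1\rho}$. Condition \eqref{eq:mod} follows from \eqref{eq:W1}. Using Lemma \ref{lem:low}(ii), we obtain
\[
Y(\rho)\le CY(K\rho)+C_\e K^CX^{s/P}Y(K_1\rho)^{1-s/P},\qquad X=\Big(\sum_J\|S_rf_J\|_p^q\Big)^{a/q}.
\]
Since $Y(\rho)$ is finite and $K^\e$ is large, \eqref{eq:max} lets us absorb the first term and divide by $Y(\rho)^{1-s/P}$. Hence $Y(\rho)\lesssim_\e K^{CP/s}X$. With \eqref{eq:Yr}, this proves the estimate with a loss of $N^{O(\e)}$.
\end{proof}

\subsection{A multilinear inequality}

The next lemma combines the broad-narrow argument of \cite{BG} with the classical use of the Hausdorff--Young inequality for curves, as in \cite{Pr}.

\begin{lemma}\label{lem:broad}
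Assume \eqref{eq:hyp}. Let $K\le M$, $2\le p<\infty$ and $\frac1a=\max(\frac12,1-\frac mp)$. Then $f=\sum_Jf_J$ satisfies
\[
\|f\|_p\lesssim\Big(\sum_{\tau\in\mP_{1/K}}\|f_\tau\|_p^p\Big)^{\frac1p}+K^C\Big\|\Big(\sum_J|f_J|^a\Big)^{\frac1a}\Big\|_p .
\]
\end{lemma}

\begin{proof}
At a given point, consider those $\tau\in\mP_{1/K}$ with $|f_\tau|\ge K^{-1}\max_{\tau'}|f_{\tau'}|$. If there are fewer than $2m-1$ of them, then $|f|\le2m\max_\tau|f_\tau|$. Otherwise $m$ of them, say $\tau_1,\dots,\tau_m$, are pairwise nonadjacent, and $|f|\le K^2\prod_i|f_{\tau_i}|^{1/m}$. There are at most $K^m$ such tuples. So it suffices to bound $\||\Phi|^{1/m}\|_p$, for one product $\Phi=\prod_if_{\tau_i}$, by the second term.

Expand $\Phi$ as a sum of products $\prod_if_{J_i}$ with $J_i\subset\tau_i$. Each product has spectrum in a ball of radius $O(1/M)$ about $\sum_i\gamma(t_{J_i})$. For $t_i,t_i'\in\tau_i$ we can write $\sum_i(\gamma(t_i)-\gamma(t_i'))=\sum_i(t_i-t_i')\mathbf v_i$, where $\mathbf v_i$ is an average of values of $\gamma'$ on $\tau_i$. By \eqref{eq:vdm}, $|\det(\mathbf v_1,\dots,\mathbf v_m)|\gtrsim K^{-d}$. The centers of the balls are therefore $cK^{-d}/M$-separated, and bounded dilates of the balls have overlap $O(K^C)$.

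Let $\psi_z=\psi((\cdot-z)/M)$, where $\psi$ is a Schwartz function with compact spectrum and $|\psi|\ge1$ on the unit ball. The exponent dual to $a$ is $a'=\max(2,p/m)$. Interpolation between $L^2$ orthogonality and the triangle inequality in $L^\infty$ gives
\[
\|\Phi\psi_z\|_{a'}\lesssim K^C\Big(\sum_{J_1,\dots,J_m}\Big\|\psi_z\prod_if_{J_i}\Big\|_{a'}^a\Big)^{1/a}.
\]
Put $G_J=|f_J|*w_M$. Then $|f_J(y)|\lesssim G_J(y)\lesssim(1+|y-z|/M)^{2m+2}G_J(z)$. As $p/m\le a'$, it follows that
\[
\Big(M^{-m}\int_{B(z,M)}|\Phi|^{p/m}\Big)^{m/p}\lesssim K^C\Big(\sum_JG_J(z)^a\Big)^{m/a}.
\]
Raise this to the power $p/m$ and integrate in $z$. Minkowski's inequality then removes the convolution with $w_M$.
\end{proof}

\section{Proof of Theorem \ref{thm:box}}

Fix $\gamma$, $\Omega$ and $\sigma$ as in Theorem \ref{thm:box}, and write $\alpha=\frac12-\frac1q$. A number $t\ge0$ is a \emph{grid value} if $N^t$ is a power of two. For grid values $0\le v\le u\le1$, let $\mD(u,v)$ be the best constant in
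\[
\|S_{N^{1-v}}f_I\|_p\le\mD(u,v)\Big(\sum_{\theta\subset I}\|f_\theta\|_p^q\Big)^{1/q},
\]
over all $I\in\mP_{N^{u-1}}$ and all Schwartz $f_\theta$ with $\spec f_\theta\subset\mC_\theta$. Thus $I$ contains $N^u$ caps, grouped in blocks of $N^v$, and $\mD(1,1)=\Dec_{p,q}(\Omega,N)$. The inequalities of Minkowski, H\"older and Cauchy--Schwarz give
\begin{align}
\mD(u,v)&\le N^{\alpha_+(u-v)+(1-1/q)v},\label{eq:T1}\\
\mD(u,v)&\le N^{(u-u')/2+(v-v')/2}\,\mD(u',v')\qquad(u'\le u,\ v'\le\min(u',v)).\label{eq:T2}
\end{align}
Define
\[
E(u,v)=\max\Big\{\alpha_+u,\ \max_{0\le u'\le u,\ 0\le v'\le\min(u',v)}\Lambda(u',v')\Big\}.
\]
This function is nondecreasing in each variable. Since $\Lambda(0,0)=0$, we have $E(1,1)=E_{p,q}(\sigma)$. We will prove that
\begin{equation}\label{eq:goal}
\mD(u,v)\lessapprox N^{E(u,v)},
\end{equation}
uniformly in $u$, $v$ and $\sigma$.

The proof is an induction on the number of variables in which there is still room to decouple. For $v>0$, let $m(u,v)$ be the number of indices $j$ with $v+(j-1)u>\sigma_j$. By \eqref{eq:adm} and $u\le1$, these indices are $1,\dots,m(u,v)$. Put $m(u,0)=0$. The function $m(u,v)$ is also nondecreasing in each variable.

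Fix a small $\delta>0$. By \eqref{eq:T1} we may assume that $N$ is large in terms of $\delta$. Choose grid values $\eta\in[\delta,2\delta]$ and $\kappa\in[\delta^2,2\delta^2]$, and put $M=N^\eta$ and $K=N^\kappa$.

\subsection{Two recursive inequalities}

For $1\le m\le n$, set
\[
b_m=\frac12-\frac1q-\frac{d_m}p,\qquad b_m'=1-\frac1q-\frac{d_{m+1}}p=b_m+\frac12-\frac mp .
\]

\begin{lemma}\label{lem:rec}
Suppose that $u\le1-\eta$, $0\le v_1\le u-\eta$ and
\begin{equation}\label{eq:room}
v_1+(m-1)(u-\eta)\ge\sigma_m .
\end{equation}
Then, for $v_1\le v\le u-\eta$,
\begin{equation}\label{eq:recA}
\mD(u,v)\lessapprox M^{(b_m)_+}\mD(u-\eta,v)+M\mD(u-\eta,v_1).
\end{equation}
Moreover,
\begin{equation}\label{eq:recB}
\begin{split}
\mD(u,u)\le{}&C\mD(u-\kappa,u-\kappa)\\
&+C_\e N^\e K^C\Big(M^{(b'_m)_+}\mD(u-\eta,u-\eta)+M\mD(u-\eta,v_1)\Big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
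Fix $I\in\mP_{N^{u-1}}$ and freeze $x_{m+1},\dots,x_n$. This replaces each spectrum by a subset of its image under the projection $\pi$ to the first $m$ coordinates. Since the $L_j$ decrease, $\pi\Omega^*\subset B(0,CN^{\sigma_m-m})$.

Let $T$ send $|I|^j\pi\gamma^{(j)}(t_I)$ to the $j$-th standard basis vector of $\R^m$, for $1\le j\le m$. Since $\gamma\in\mathfrak C(A)$, we have $\|T\|\lesssim|I|^{-m}$. The curve
\[
\Gamma(t)=T\pi\big(\gamma(t_I+|I|t)-\gamma(t_I)\big)
\]
satisfies $|\Gamma^{(m+1)}|\lesssim|I|\le N^{-\delta}$, so it is normalized. Make the corresponding modulation and linear change of variables, and identify $I$ with $[0,1]$. Let $r_1=N^{u-v_1}$. By \eqref{eq:nest}, for $\omega\in\mP_{1/r_1}$ the new function $f_\omega$ has spectrum in
\[
\Gamma(t_\omega)+Ar_1^{-1}\Pi_\omega+B(0,CN^{\sigma_m-mu}),
\]
where $\Pi_\omega$ now refers to $\Gamma$. Condition \eqref{eq:room} says exactly that $N^{\sigma_m-mu}\le r_1^{-1}M^{1-m}$. By \eqref{eq:norm}, $\Pi_J\supset B(0,cM^{1-m})$ for $J\in\mP_{1/M}$. So \eqref{eq:hyp} holds, with a larger constant.

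For \eqref{eq:recA}, apply Proposition \ref{prop:hl} with $a=2$ and $r=N^{u-v}$. For \eqref{eq:recB}, apply Lemma \ref{lem:broad}, and then Proposition \ref{prop:hl} with the same $a$ and with $r=M$. If $p\ge2m$, then $\frac1a-\frac1q-\frac{d_m}p=b_m'$. If $p<2m$, this number equals $b_m\le\frac12-\frac{d_m+1}p<0$, so no power of $M$ is lost.

In both cases, undo the change of variables and take $L^p$ norms in the frozen variables. Since $q\le p$, Minkowski's inequality and the definition of $\mD$ give the stated bounds.
\end{proof}

\subsection{Estimates for the exponents}

\begin{lemma}\label{lem:exp}
Suppose that $v>0$ and $m(u,v)\le m$.
\begin{enumerate}
\item[(i)] If $v\le u-\eta$, then $E(u-\eta,v)+\eta(b_m)_+\le E(u,v)$.
\item[(ii)] If $v=u\ge\eta$, then $E(u-\eta,u-\eta)+\eta(b_m')_+\le E(u,u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the region $u'\le u$, $v'\le v$, the terms with $j>m$ in \eqref{eq:Lambda} vanish. Since $t-t_+$ is nondecreasing in $t$, the function
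\begin{equation}\label{eq:mono}
\Lambda(u',v')-b_mu'-\Big(\frac12-\frac mp\Big)v'
\end{equation}
is nondecreasing in each variable on this region.

(i) As $E$ is monotone, we may assume $b_m>0$. Then $p/2>d_m+p/q\ge m$. By \eqref{eq:mono}, $\Lambda$ is nondecreasing in each variable on the region, so
\[
E(u-\eta,v)=\max\{\alpha_+(u-\eta),\Lambda(u-\eta,v)\}.
\]
Now use $b_m\le\alpha_+$ and $\Lambda(u-\eta,v)+\eta b_m\le\Lambda(u,v)$.

(ii) We may assume $b_m'>0$. Then $p>d_{m+1}+p/q\ge2m$. By \eqref{eq:mono}, $\Lambda$ is nondecreasing in $v'$, and $\Lambda(t,t)-b_m't$ is nondecreasing on $[0,u]$. Hence
\[
E(u-\eta,u-\eta)=\max\{\alpha_+(u-\eta),\Lambda(u-\eta,u-\eta)\}.
\]
The same monotonicity gives $\Lambda(u-\eta,u-\eta)+\eta b_m'\le\Lambda(u,u)$ and $b_m'u\le\Lambda(u,u)$. Finally,
\[
\alpha_+(u-\eta)+\eta b_m'\le\max(\alpha_+u,b_m'u)\le E(u,u).\qedhere
\]
\end{proof}

\subsection{The induction}

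We show by induction on $m$ that \eqref{eq:goal} holds at all grid points with $m(u,v)\le m$.

Let $m(u,v)=0$. If $v=0$, the exponent in \eqref{eq:T1} is $\alpha_+u$. If $v>0$, it is $\max\{\Lambda(u,v),\Lambda(v,v)\}$. In either case it is at most $E(u,v)$.

Now let $m\ge1$, and consider only grid points with $m(u,v)\le m$. Put $\tD=N^{-E}\mD$. Since $E$ is monotone, \eqref{eq:T2} also holds for $\tD$. Call $(u,v)$ \emph{terminal} if
\[
m\big((u-3\eta)_+,(v-3\eta)_+\big)<m .
\]
At a terminal point, \eqref{eq:T2} and the induction hypothesis give $\tD\lessapprox M^3$.

Suppose that $(u,v)$ is not terminal and $u\le1-\eta$. Then $v>3\eta$ and $v-3\eta+(m-1)(u-3\eta)>\sigma_m$. So the least grid value $v_1$ satisfying \eqref{eq:room} is at most $v-3\eta$. By minimality, either $v_1\le3\eta$ or $v_1-3\eta+(m-1)(u-\eta)<\sigma_m$. In both cases $(u-\eta,v_1)$ is terminal. We apply Lemmas \ref{lem:rec} and \ref{lem:exp}, taking $\e=\delta^2$ in all losses. This gives
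\begin{equation}\label{eq:itB}
\tD(u,u)\le C\tD(u-\kappa,u-\kappa)+C_\delta N^{C\delta^2}\big(\tD(u-\eta,u-\eta)+M^4\big)
\end{equation}
if $v=u$, and
\begin{equation}\label{eq:itA}
\tD(u,v)\le C_\delta N^{C\delta^2}\big(\tD(u-\eta,v)+M^4\big)
\end{equation}
if $v\le u-\eta$. Here $C$ does not depend on $\delta$.

Iterate \eqref{eq:itB} until terminal points are reached. Each branch has $O(\delta^{-2})$ steps. The factor $N^{C\delta^2}$ occurs $O(\delta^{-1})$ times along it, and a power of $M$ occurs only once, at the end. Therefore
\[
\tD(u,u)\lesssim_\delta N^{O(\delta)}\qquad(u\le1-\eta).
\]
By \eqref{eq:T2}, applied with $(u',v')=(v,v)$, the same bound holds when $u-\eta<v\le u\le1-\eta$. From any other point with $u\le1-\eta$, at most $1/\delta$ applications of \eqref{eq:itA} lead to such a point or to a terminal one. So the bound holds whenever $u\le1-\eta$. One more use of \eqref{eq:T2} removes this restriction. Since $\delta$ was arbitrary, the induction closes.

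The case $m=n$, $u=v=1$ is Theorem \ref{thm:box}. This also completes the proof of Theorem \ref{thm:main}.\qed

\section{Proof of Theorem \ref{thm:sums} and Corollary \ref{cor:sqrt}}\label{sec:sums}

Let $t_k\in[0,1]$ be $c/N$-separated, and let $N'\sim N$ be a power of two. Let $\psi$ be a bump adapted to $\Omega$, with $\psi\ge1$ on $\Omega$, $\|\psi\|_p^p\lesssim|\Omega|$ and $\spec\psi\subset\Omega^*$. Assign each $t_k$ to one $\theta\in\mP_{1/N'}$ containing it, and let $f_\theta=\psi\sum_{t_k\in\theta}a_ke(x\cdot\gamma(t_k))$. Each sum has $O(1)$ terms, and $\spec f_\theta\subset\mC_\theta$. Hence
\begin{equation}\label{eq:discrete}
\Big(\frac1{|\Omega|}\int_\Omega\Big|\sum_ka_ke(x\cdot\gamma(t_k))\Big|^pdx\Big)^{\frac1p}\lesssim\Dec_{p,q}(\Omega,N')\,\|a\|_q .
\end{equation}
By modulating the coefficients, we get the same bound on every translate of $\Omega$.

\begin{proof}[Proof of Theorem \ref{thm:sums}]
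Take $\gamma(t)=(t,\dots,t^n)$ and $t_k=k/N$, and use $N^jx_j$ as the new $j$-th variable. The sum then has period $N^j$ in this variable. So the mean over $Q$ equals the mean over $\prod_j[0,L_j]$, where $L_j=N^n$ if $\sigma_j=0$ and $L_j=N^{j-\sigma_j}$ otherwise. By \eqref{eq:adm}, $L_1\ge\dots\ge L_n$. Now apply \eqref{eq:discrete} and Theorem \ref{thm:box}. Passing from $N$ to $N'$ changes each $\sigma_j$ by $O(1/\log N)$, which affects only the constant.
\end{proof}

\begin{proof}[Proof of \eqref{eq:two}]
The hypothesis and $q\le p$ give $p\ge d_{n+1}+1\ge2n$. By \eqref{eq:norm}, $|U_{I,r}|\lesssim r^n|I|^{-d_n}$. By polarity, $|U_{\theta,N}|\sim|\mC_\theta|^{-1}$. Since $r\ge|I|^{-1}$,
\[
(N|I|)^{\frac12-\frac1q}\Big(\frac Nr\Big)^{\frac12}|U_{I,r}|^{\frac1p}
\lesssim N^{1-\frac1q}|I|^{1-\frac1q-\frac{d_{n+1}}p}\le N^{1-\frac1q}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sqrt}]
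Let $\gamma$ be the given curve, affinely reparametrized by $[0,1]$. Rescale $x_1,\dots,x_k$ as above. By periodicity it suffices to bound the mean over a translate of
\[
\Omega=[-N^{k+1},N^{k+1}]^k\times\prod_{j>k}[-N^{\ell_j},N^{\ell_j}].
\]
Fix $\theta$, and consider the set defined by $|x\cdot\gamma^{(j)}(t_\theta)|\le N^j$ for $j\le k$ and $|x_j|\le N^{\ell_j}$ for $j>k$. These conditions form a triangular system. So the set has volume $\sim N^{p/2}$, and $|x|\lesssim N^{k+1}$ on it. By \eqref{eq:norm}, it lies in a bounded dilate of $U_{\theta,N'}$. Hence $|\mC_\theta|\lesssim N^{-p/2}$. Theorem \ref{thm:main} and \eqref{eq:two} with $q=p$ give $\Dec_{p,p}(\Omega,N')\lessapprox N^{1/2-1/p}$. Since $\|a\|_p\lesssim N^{1/p}$, the result follows from \eqref{eq:discrete}.
\end{proof}

It remains to justify the exponent $\min(4n-2,22)$ from the introduction. By Theorem \ref{thm:main} and Lemma \ref{lem:vol}, we must decide when $\Lambda\le\frac12-\frac1p$ everywhere, for $q=p$ and $\sigma_j=(j-2)_+$. The value $\Lambda(1,1)=1-\frac{2n}p$ forces $p\le4n-2$. For $n\ge6$, the value $\Lambda(\frac23,\frac23)=\frac23-\frac{14}{3p}$ forces $p\le22$. Conversely, if $n\le6$, then $4n-2\ge d_{n+1}+1$, and \eqref{eq:two} with $|\mC_\theta|\sim N^{1-2n}$ gives the bound at $p=4n-2$. Since $\Lambda$ does not increase with $n$, the bound holds at $p=22$ for all $n\ge6$. Smaller $p$ follow because $\Lambda$ is affine in $1/p$ and $\Lambda\le0$ at $p=2$.

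\end{document}
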